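\documentclass[letterpaper,12pt]{amsart}

\usepackage[margin=1.14in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,booktabs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vir}{\operatorname{vir}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\tr}{\operatorname{tr}}
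\newcommand{\SL}{\operatorname{SL}}
\newcommand{\NE}{\operatorname{NE}}

\title{Higher genus Gromov--Witten theory without rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
By Mori's theorem, a smooth projective variety of dimension at least four
with no rational curves has vanishing Gromov--Witten invariants in genus
at least two. We show that this fails for closed symplectic manifolds of
every real dimension $2n\ge8$. The examples are aspherical torus bundles
over a surface, and we determine their descendant invariants in all
genera and all curve classes. The answer is a signed sum of theta series
of positive definite lattices, indexed by the unramified covers of the
surface. For odd $n$, we obtain examples whose classes with nonzero
invariants violate the cone theorem. As an application of the
construction in real dimension six, we find symplectic Calabi--Yau
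manifolds, diffeomorphic to projective threefolds, which satisfy the
Virasoro constraints up to arbitrarily high genus but admit no Hodge
decomposition for which the constraints hold in all genera.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Gromov--Witten theory of symplectic manifolds}

Let $(X,\omega)$ be a closed connected symplectic manifold of real
dimension $2n$. For a tame almost complex structure, let
$\Mbar_{g,k}(X,\beta)$ be the space of $k$-pointed stable maps of genus
$g$ and class $\beta\in H_2(X,\Z)$. The descendant invariants are
\[
 \Big\langle\prod_{i=1}^k\gamma_i\psi_i^{l_i}\Big\rangle_{g,\beta}
 :=\int_{[\Mbar_{g,k}(X,\beta)]^{\vir}}
   \prod_{i=1}^k\psi_i^{l_i}\ev_i^*\gamma_i,
 \qquad \gamma_i\in H^*(X,\C).
\]
The space without markings has complex virtual dimension
\begin{equation}\label{eq:vdim}
 v(g,\beta)=(n-3)(1-g)+\int_\beta c_1(X).
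\end{equation}
When $v(g,\beta)=0$, we write $N_{g,\beta}$ for the degree of its virtual
class. We use four standard properties of the virtual class
\cite{FO,LiT,HS}.
\begin{enumerate}
\item[(V1)] The invariants do not depend on the tame almost complex
structure, and they vanish if the moduli space is empty.
\item[(V2)] If every stable map is regular, the virtual class is the
fundamental class of the oriented orbifold of stable maps.
\item[(V3)] For $g\ge2$, the pointed virtual classes are pulled back from
the unpointed one. In particular, all invariants vanish if $v(g,\beta)<0$.
\item[(V4)] For $\beta=0$, the virtual class is the Euler class of
$\mathbb E^\vee\boxtimes TX$ on $\Mbar_{g,k}\times X$, where $\mathbb E$
is the Hodge bundle.
\end{enumerate}

For projective targets, two general statements govern the higher genus
theory. The first is the Virasoro conjecture of Eguchi, Hori, Xiong and
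Katz \cite{EHX,Get}. Givental and Teleman proved it for semisimple
targets \cite{Giv,Tel}, and Okounkov and Pandharipande proved it for
curves \cite{OP}. Guo, Wu and You \cite{GWY} showed that it passes
through complete degenerations, and deduced it for Enriques surfaces.
Proofs have been announced for complete intersections by OpenAI
\cite{OAI}, and for all smooth projective varieties by Liu and Wang
\cite{LWa}.

The second statement is a consequence of bend-and-break. If a smooth
projective variety contains no rational curve, its canonical class is nef
\cite{Mor}. Formula \eqref{eq:vdim} then gives the following vanishing.
\begin{equation}\label{eq:mori}
 \begin{gathered}
 \text{If $n\ge4$ and $X$ has no rational curves,}\\
 \text{then all invariants of genus $g\ge2$ vanish.}
 \end{gathered}
\end{equation}

The invariants themselves are symplectic, and so is the degeneration
formula. One may therefore ask whether these two statements are
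symplectic as well. The genus-zero Virasoro constraints are, by Liu and
Tian \cite{LT}. Ruan \cite{Rua} proposed to develop Mori theory for
symplectic manifolds by means of Gromov--Witten invariants, and in real
dimension four such a theory follows from the work of Taubes and A.~Liu
\cite{Tau,Liu}. We answer the question by computing a family of examples.

\subsection{Invariants without rational curves}

Our main result is that \eqref{eq:mori} fails in every dimension to which
it applies.

\begin{thm}\label{thm:main}
For every $n\ge4$, there is a closed symplectic manifold $X$ of real
dimension $2n$ with the following properties.
\begin{enumerate}
\item The universal cover of $X$ is diffeomorphic to $\R^{2n}$. In
particular, no tame almost complex structure has a nonconstant
holomorphic sphere.
\item For $g=2$, and for infinitely many other $g$, there is a class
$\beta$ with
\[
 N_{g,\beta}\ne0,\qquad \int_\beta c_1(X)=(n-3)(g-1)>0.
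\]
\end{enumerate}
\end{thm}

We prove it by determining all invariants of these manifolds. Let
$\Sigma$ be a closed oriented surface of genus $h\ge2$. We call
$\rho:\pi_1\Sigma\to\SL_2(\R)$ \emph{Fuchsian} if there is a
$\rho$-equivariant orientation-preserving diffeomorphism from the
universal cover of $\Sigma$ to the upper half-plane $\HH$.

\begin{defn}\label{def:lattice}
A \emph{Fuchsian lattice} of rank $2m$ is a local system $\Lambda$ of
free abelian groups on $\Sigma$, together with a decomposition
\[
 V:=\Lambda\otimes\R=V_1\oplus\cdots\oplus V_m,
\]
where $V_a$ is the rank two local system of a Fuchsian representation
$\rho_a$. It is \emph{even} if the $\rho_a$ occur in equal pairs.
\end{defn}

Fuchsian lattices exist for every $m\ge2$, already with $h=2$
(Proposition~\ref{prop:existence}). Let $\Omega$ be the sum of the
standard area forms of the $V_a$, and let $\sigma$ be an area form on
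$\Sigma$ of total area one. The flat torus bundle
\[
 \pi:X_\Lambda:=V/\Lambda\longrightarrow\Sigma
\]
carries the symplectic form $\omega=\pi^*\sigma+\Omega$ and has real
dimension $2n$, where $n=m+1$. Set
\[
 d(\beta)=\int_\beta\pi^*\sigma,\qquad e(\beta)=\int_\beta\Omega,\qquad
 g_d=d(h-1)+1.
\]

Let $\operatorname{Cov}_d$ be the set of isomorphism classes of connected
unramified covers $\phi:C\to\Sigma$ of degree $d$. Such a surface $C$ has
genus $g_d$. We use the same letters for local systems on $\Sigma$ and
their pullbacks to $C$, and put
\[
 \langle x,y\rangle=\int_C\Omega(x\wedge y),\qquad x,y\in H^1(C,V).
\]
Write $M_1(G)$ for the space of holomorphic automorphic forms of weight
one for a group $G\subset\SL_2(\R)$, and define
\begin{equation}\label{eq:sign}
 \varepsilon(\phi)=\prod_{a=1}^m(-1)^{\dim M_1(\rho_a(\pi_1C))}.
\end{equation}
This sign is $+1$ if $\Lambda$ is even. Fix a complex structure on
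$\Sigma$, and let $C[k]$ be the fiber of $\Mbar_{g_d,k}\to\Mbar_{g_d}$
over $C$.

\begin{thm}\label{thm:formula}
Let $\Lambda$ be a Fuchsian lattice with $m\ge2$, and let $X=X_\Lambda$.
\begin{enumerate}
\item If $d(\beta)\le0$ and $(g,\beta)\ne(0,0)$, all invariants of genus
$g$ and class $\beta$ vanish.
\item If $d=d(\beta)\ge1$, all invariants of class $\beta$ vanish in genus
$g<g_d$. If $n\ge4$, they also vanish in genus $g>g_d$.
\item For $\phi\in\operatorname{Cov}_d$, the form $\langle-,-\rangle$ on
$H^1(C,V)$ is positive definite. Each $x\in H^1(C,\Lambda)$ determines a
lift $f_x:C\to X$ of $\phi$ with $e(f_{x*}[C])=\frac12\langle x,x\rangle$.
For $d=d(\beta)\ge1$,
\begin{equation}\label{eq:formula}
 \Big\langle\prod_{i=1}^k\gamma_i\psi_i^{l_i}\Big\rangle_{g_d,\beta}
 =\sum_{\phi\in\operatorname{Cov}_d}\frac{\varepsilon(\phi)}{|\Aut\phi|}
  \sum_{\substack{x\in H^1(C,\Lambda)\\ f_{x*}[C]=\beta}}
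  \int_{C[k]}\prod_{i=1}^k\psi_i^{l_i}\ev_i^*f_x^*\gamma_i .
\end{equation}
\end{enumerate}
\end{thm}

For $n\ge4$, this determines the whole descendant potential. Without
insertions, \eqref{eq:formula} gives a sum of theta series:
\[
 \sum_{d(\beta)=d}N_{g_d,\beta}\,q^{e(\beta)}
 =\sum_{\phi\in\operatorname{Cov}_d}\frac{\varepsilon(\phi)}{|\Aut\phi|}
  \sum_{x\in H^1(C,\Lambda)}q^{\langle x,x\rangle/2}.
\]

Let $\NE(X)\subset H_2(X,\R)$ be the closed convex cone generated by the
classes with a nonzero Gromov--Witten invariant. The cone theorem
\cite{Mor} says that, for every $\delta>0$, the closed cone of curves of a
projective manifold is generated by its part where $c_1\le\delta\omega$
and by finitely many rays.

\begin{cor}[see Corollary~\ref{cor:cone}]\label{cor:cone-intro}
For every odd $n\ge5$, the manifold in Theorem~\ref{thm:main} can be
chosen so that $\NE(X)$ has no such description for any sufficiently
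small $\delta>0$.
\end{cor}

Several ingredients are classical. The symplectic form is Thurston's
\cite{Thu}. The monodromy of $V$ is a maximal representation \cite{BIW},
and the definiteness of $H^1(C,V)$ is the extremal case of Meyer's
signature formula \cite{Mey}. Maximal representations in arithmetic
groups were constructed by Audibert \cite{Aud}; we give a direct
construction because we need every rank. The linearized operator is a sum
of the operators used by Lee and Parker for K\"ahler surfaces \cite{LP},
and the computation of its sign is their argument. The closest earlier
examples known to us are the twistor spaces of Fine and Panov
\cite{FP,Fin}. Their tame almost complex structures also arise by
reversing a complex structure along the fibers. Those manifolds, however,
are covered by rational curves.

\subsection{Virasoro constraints for symplectic Calabi--Yau threefolds}

The Virasoro operators depend on a Hodge decomposition. For a symplectic
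manifold, we use this term for a decomposition
$H^k(X,\C)=\bigoplus_{p+q=k}H^{p,q}$, with $p,q\in\Z$, which is compatible
with cup product and satisfies $\overline{H^{p,q}}=H^{q,p}$ and
$c_1(X)\in H^{1,1}$. The usual formulas \cite[Section~1.1]{GWY} then define
operators $L_k$ acting on the descendant partition function $Z$. Let
$\Vir_g$ be the assertion that the coefficient of $\hbar^{g-1}$ in
$Z^{-1}L_kZ$ vanishes for all $k\ge-1$.

It is known that $\Vir_1$ contains the Libgober--Wood identity between
Hodge and Chern numbers \cite{LWo,Get}, which a general symplectic manifold
has no reason to satisfy. The following manifolds pass this test, and all
further tests up to any prescribed genus.

\begin{thm}[see Theorem~\ref{thm:virasoro}]\label{thm:virasoro-intro}
For arbitrarily large $h$, there are a smooth projective threefold $Y$ and
a symplectic form on its underlying manifold, with trivial Chern classes,
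whose Gromov--Witten theory has the following properties.
\begin{enumerate}
\item For the Hodge decomposition of $Y$, $\Vir_g$ holds for every $g<h$.
\item There is no Hodge decomposition for which both $\Vir_1$ and $\Vir_h$
hold.
\end{enumerate}
\end{thm}

\begin{rmk}
Our results concern non-K\"ahler symplectic forms. We prove no new case of
the Virasoro conjecture for projective varieties, and we do not use the
announcements \cite{OAI,LWa}. For $n=3$, we do not compute the invariants
of genus $g>g_d$.
\end{rmk}

\subsection{Organization of the paper}
In Section~\ref{sec:construction} we construct Fuchsian lattices and the
manifolds $X_\Lambda$. Theorems~\ref{thm:formula} and~\ref{thm:main} are
proved in Section~\ref{sec:invariants}. Section~\ref{sec:cone} describes
the cone $\NE(X)$, and Section~\ref{sec:virasoro} deals with the Virasoro
constraints. The main symbols are listed in Appendix~\ref{app:notation}.

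\section{Construction of the torus bundles}\label{sec:construction}

\subsection{Fuchsian local systems}\label{subsec:fuchsian}

Let $\rho$ be Fuchsian, and identify $\Sigma$ with
$\rho(\pi_1\Sigma)\backslash\HH$. A smooth section of the associated flat
bundle is a map $v=(v_1,v_2)^{T}:\HH\to\R^2$ with
$v(\gamma\tau)=\gamma v(\tau)$ for $\gamma\in\rho(\pi_1\Sigma)$. Put
$y=\operatorname{Im}\tau$ and
\begin{equation}\label{eq:s}
 s=\frac{v_1-\bar\tau v_2}{y}.
\end{equation}
For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$,
the function $v_1-\tau v_2$ is multiplied by $(c\tau+d)^{-1}$, and $y$ by
$|c\tau+d|^{-2}$. Hence
\[
 s(\gamma\tau)=(c\tau+d)\,s(\tau).
\]
Thus \eqref{eq:s} identifies the flat bundle with the line bundle $\theta$
of automorphic forms of weight one, and $\theta^2=K_\Sigma$. On each
fiber,
\[
 dv_1\wedge dv_2=y\,d(\operatorname{Re}s)\wedge d(\operatorname{Im}s).
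\]
The complex structure of $\theta$ is therefore compatible with the standard
area form. We conclude that each summand of a Fuchsian lattice, viewed as
a symplectic vector bundle, satisfies
\begin{equation}\label{eq:degree}
 \deg V_a=h-1.
\end{equation}

We also record the $(0,1)$-part of the flat connection. Since
$v_2=(s-\bar s)/2i$ and $\partial_{\bar\tau}y=i/2$,
\begin{equation}\label{eq:dirac}
 \frac{\partial_{\bar\tau}v_1-\bar\tau\,\partial_{\bar\tau}v_2}{y}
 =\partial_{\bar\tau}s+\frac{v_2}{y}+\frac{is}{2y}
 =\partial_{\bar\tau}s+\frac{i}{2y}\,\bar s .
\end{equation}

\subsection{Existence of Fuchsian lattices}

The group $\SL_2(\Z)$ is virtually free, so no Fuchsian lattice has $m=1$.
This is the only restriction on $m$.

\begin{prop}\label{prop:existence}
For every $m\ge2$, the surface of genus two carries a Fuchsian lattice of
rank $2m$. For every even $m\ge4$, it carries an even one.
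\end{prop}

\begin{proof}
Let $u$ be a totally real algebraic integer such that $u$, $u-1$ and $u+1$
are units in $R=\Z[u]$. Then $u-u^{-1}$ is a unit. Set
$r=5(u-u^{-1})^{-2}\in R$ and
\[
 A=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix},\qquad
 B=\begin{pmatrix}1&1\\r&1+r\end{pmatrix},\qquad
 T=[A,B]=ABA^{-1}B^{-1}.
\]
These matrices lie in $\SL_2(R)$, and
\[
 \tr T=2-r(u-u^{-1})^2=-3.
\]
The matrix $S=1+T$ commutes with $T$, and $\det S=2+\tr T=-1$. Therefore
\[
 [A,B]\,[SBS^{-1},SAS^{-1}]=T\cdot ST^{-1}S^{-1}=1.
\]
The four matrices $A,B,SBS^{-1},SAS^{-1}$ thus define a representation
$\rho$ of the genus two surface group in $\SL_2(R)$.

Fix an embedding $R\to\R$. Since $\tr[A,B]<-2$, the pair $A,B$ is the
holonomy of a hyperbolic one-holed torus with geodesic boundary, and $T$ is
the holonomy of the boundary. This is a classical theorem of Fricke; see
\cite[Section~3]{Gol}. The matrix $S$ acts on $\HH$ as an
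orientation-reversing isometry commuting with $T$. It is therefore a glide
reflection along the axis of $T$, and it exchanges the two sides of that
axis. Hence $SAS^{-1},SBS^{-1}$ is the holonomy of the mirror image of the
one-holed torus, placed on the other side of the axis. Gluing the two tori
gives a closed hyperbolic surface with holonomy $\rho$. After conjugating
by $\operatorname{diag}(1,-1)$ if necessary, $\rho$ is Fuchsian.

This applies to every real embedding of $R$, so $\Lambda=R^2$ is a Fuchsian
lattice with $m=[\Q(u):\Q]$. The polynomials
\[
 u^2-u-1,\qquad u^3+u^2-2u-1
\]
are irreducible, have only real roots, and take values $\pm1$ at $0$, $1$
and $-1$. They give $m=2$ and $m=3$. Direct sums give every $m\ge2$, and
the lattices $\Lambda\oplus\Lambda$ are even.
\end{proof}

\begin{example}\label{ex:kuga}
Let $\mathcal O$ be an order in an indefinite quaternion division algebra
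over $\Q$, so that $\mathcal O\otimes\R=\operatorname{Mat}_2(\R)$. Let
$\Gamma$ be a torsion-free subgroup of finite index in its group of units
of norm one. Then $\Sigma=\Gamma\backslash\HH$ is a compact Shimura curve,
and its genus can be made arbitrarily large by shrinking $\Gamma$. Left
multiplication makes $\Lambda=\mathcal O$ an even Fuchsian lattice with
$m=2$. The summands $V_1\cong V_2$ are the two columns of
$\operatorname{Mat}_2(\R)$.

If we use the coordinate $v_1-\tau v_2$ on each column, then $X_\Lambda$
becomes a holomorphic family of abelian surfaces. This is the Kuga
threefold $Y$, which is smooth and projective \cite{KS}. The coordinate
\eqref{eq:s} defines the opposite complex structure on the fibers.
\end{example}

\subsection{The symplectic structure}\label{subsec:symplectic}

Let $\Lambda$ be a Fuchsian lattice and $X=X_\Lambda$. The universal cover
of $X$ is $\HH\times\R^{2m}$. The flat connection gives a splitting
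\[
 TX=\pi^*T\Sigma\oplus\pi^*V.
\]
The second projection is a closed one-form $\vartheta$ on $X$ with values
in $\pi^*V$. We regard $\Omega$ as the closed two-form
$\frac12\Omega(\vartheta\wedge\vartheta)$ on $X$. Then
$\omega=\pi^*\sigma+\Omega$ is symplectic. By \eqref{eq:degree} and
\eqref{eq:vdim},
\begin{equation}\label{eq:c1}
 \int_\beta c_1(X)=(n-3)(h-1)\,d(\beta),\qquad
 v(g,\beta)=(n-3)\big(g_{d(\beta)}-g\big).
\end{equation}

Let $j$ be an $\Omega$-tame complex structure on the vector bundle $V$.
Together with the complex structure of $\Sigma$, it defines an
$\omega$-tame almost complex structure $J_j$ on $X$ preserving the
splitting. The projection $\pi$ is $J_j$-holomorphic. In particular, there
are no $J_j$-holomorphic stable maps with $d(\beta)<0$.

\section{Computation of the invariants}\label{sec:invariants}

In Sections~\ref{subsec:operator} and~\ref{subsec:positive} we take
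$j=\bigoplus_aj_a$, where $j_a$ is a complex structure on $V_a$ compatible
with its area form.

\subsection{The vertical operator}\label{subsec:operator}

Fix $\phi:C\to\Sigma$ in $\operatorname{Cov}_d$, and let $\nabla$ be the
flat connection of $V$ on $C$. Its antilinear part is a real
Cauchy--Riemann operator
\[
 D_\phi=\nabla^{0,1}:C^\infty(C,V)\longrightarrow\mathcal A^{0,1}(C,V).
\]
If a one-form $\alpha$ with values in $V$ is complex linear, then
\begin{equation}\label{eq:energy}
 \int_C\Omega(\alpha\wedge\alpha)\ge0,
 \quad\text{with equality only for }\alpha=0.
\end{equation}
Indeed, the integrand takes the value $2\Omega(\alpha w,j\alpha w)$ on a
pair of tangent vectors $(w,iw)$.

\begin{lem}\label{lem:invertible}
The operator $D_\phi$ is bijective, and the form $\langle-,-\rangle$ on
$H^1(C,V)$ is positive definite.
\end{lem}

\begin{proof}
By \eqref{eq:degree}, the bundle $V$ has degree $md(h-1)=m(g_d-1)$ on $C$.
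Its complex rank is $m$, so $D_\phi$ has index zero by Riemann--Roch.

Suppose that $D_\phi v=0$. Stokes' theorem gives
$\int_C\Omega(\nabla v\wedge\nabla v)=0$, so $\nabla v=0$ by
\eqref{eq:energy}. Each group $\rho_a(\pi_1C)$ contains hyperbolic
elements and hence fixes no nonzero vector. Thus $v=0$, and $D_\phi$ is
bijective.

By surjectivity, every class in $H^1(C,V)$ has a closed representative
with zero $(0,1)$-part. Positivity now follows from \eqref{eq:energy}.
\end{proof}

The determinant line of a bijective real Cauchy--Riemann operator has two
orientations. One is tautological, and the other is obtained by deforming
to a complex linear operator. Their ratio is the \emph{sign} of the
operator. It is multiplicative under direct sums and locally constant in
families of bijective operators.

\begin{lem}\label{lem:sign}
The sign of $D_\phi$ is $\varepsilon(\phi)$.
\end{lem}

\begin{proof}
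We follow \cite{LP}. It suffices to treat one summand $V_a$. The proof of
Lemma~\ref{lem:invertible} applies to this summand for every complex
structure on $\Sigma$ and every compatible $j_a$. These choices form a
connected space, so we may use those of Section~\ref{subsec:fuchsian} for
$\rho_a$. By \eqref{eq:dirac}, the operator is then $\bar\partial+E$ on
$\phi^*\theta$, where $Es=\frac{i}{2y}\bar s\,d\bar\tau$.

The hyperbolic $L^2$ product satisfies
\[
 (\bar\partial s,Es')=c\int_Cs'\,\bar\partial s\wedge d\tau
\]
for a constant $c$. By Stokes' theorem, this vanishes if $s'=s$ or if $s'$
is holomorphic. The first case gives
\[
 \|(\bar\partial+tE)s\|^2=\|\bar\partial s\|^2+t^2\|Es\|^2,
\]
so $\bar\partial+tE$ is bijective for every $t>0$. The second case shows
that $E$ maps $\ker\bar\partial$ injectively to the orthogonal complement
of the image of $\bar\partial$. As the index is zero, $E$ induces an
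antilinear isomorphism
$\ker\bar\partial\to\operatorname{coker}\bar\partial$. For small $t>0$,
the sign of $\bar\partial+tE$ is the sign of this isomorphism with respect
to the complex orientations. It equals $(-1)^{\dim_\C\ker\bar\partial}$,
and $\ker\bar\partial=M_1(\rho_a(\pi_1C))$.
\end{proof}

\subsection{Classes of positive degree}\label{subsec:positive}

\begin{lem}\label{lem:genus}
An unpointed $J_j$-holomorphic stable map $f:C\to X$ of degree $d\ge1$ over
$\Sigma$ has genus at least $g_d$. If equality holds, then $C$ is smooth
and $\pi f$ is unramified.
\end{lem}

\begin{proof}
Let the normalized components of $C$ have genera $g^{(i)}$ and degrees
$d_i\ge0$ over $\Sigma$. If $d_i>0$, the Riemann--Hurwitz formula gives
$g^{(i)}\ge d_i(h-1)+1$, with equality only for an unramified cover. The
genus of $C$ is $\sum_ig^{(i)}$ plus the first Betti number of its dual
graph. This proves the inequality.

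In case of equality, exactly one $d_i$ is positive, and that component is
unramified over $\Sigma$. All other components are rational, and the dual
graph is a tree. Since $\pi_2(X)=0$, the rational components are
contracted by $f$. Stability excludes them.
\end{proof}

\begin{prop}\label{prop:sections}
Let $\phi\in\operatorname{Cov}_d$. The $J_j$-holomorphic lifts $C\to X$ of
$\phi$ are indexed by $x\in H^1(C,\Lambda)$, equivariantly for
$\Aut\phi$. The lift $f_x$ is a regular stable map of sign
$\varepsilon(\phi)$. The form $f_x^*\vartheta$ represents the image of $x$
in $H^1(C,V)$, and $\int_Cf_x^*\Omega=\frac12\langle x,x\rangle$.
\end{prop}

\begin{proof}
A smooth lift $f$ is a section of $V/\Lambda$ over $C$. Consider the exact
sequence of sheaves
\[
 0\longrightarrow\Lambda\longrightarrow C^\infty(V)\longrightarrow
 C^\infty(V/\Lambda)\longrightarrow0 .
\]
The middle sheaf is fine and $H^0(C,\Lambda)=0$. The lifts therefore
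surject onto $H^1(C,\Lambda)$, and each fiber is a torsor under
$C^\infty(C,V)$. We choose the sign of this surjection so that the class of
$f$ is represented over $\R$ by $f^*\vartheta$.

The lift $f$ is holomorphic if and only if $(f^*\vartheta)^{0,1}=0$. The
complex structure $j$ is constant along each fiber of $\pi$, so for
$v\in C^\infty(C,V)$ we have
\begin{equation}\label{eq:affine}
 \big((f+v)^*\vartheta\big)^{0,1}=(f^*\vartheta)^{0,1}+D_\phi v .
\end{equation}
By Lemma~\ref{lem:invertible}, each torsor contains exactly one holomorphic
lift. The formula for $\int_Cf_x^*\Omega$ follows from the expression of
$\Omega$ in terms of $\vartheta$.

Since $\pi$ is holomorphic, the linearized operator on $f_x^*TX$ preserves
the vertical subbundle $V$. By \eqref{eq:affine}, it restricts there to
$D_\phi$. On the quotient $\phi^*T\Sigma=TC$ it induces $\bar\partial$.
The latter operator is injective, and the deformations of the domain map
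complex linearly and isomorphically onto its cokernel $H^1(C,TC)$. Thus
$f_x$ is regular and isolated, and its sign is that of $D_\phi$.
Lemma~\ref{lem:sign} completes the proof.
\end{proof}

\subsection{Fiber classes}

\begin{prop}\label{prop:fiber}
Suppose that $m\ge2$, $\beta\ne0$ and $d(\beta)=0$. For every $g$, there is
a tame almost complex structure with no stable map of genus $g$ and class
$\beta$.
\end{prop}

\begin{proof}
We now allow any $\Omega$-tame $j$. A $J_j$-holomorphic stable map of class
$\beta$ lies in one fiber $V_b/\Lambda_b$. Its homology class in that fiber
is a nonzero bivector $\gamma\in\bigwedge^2\Lambda_b$. Being an integral of
bivectors $w\wedge j_bw$, it can be written as
\begin{equation}\label{eq:effective}
 \gamma=\sum_{i=1}^rw_i\wedge j_bw_i,\qquad 1\le r\le m,
\end{equation}
with $w_1,\ldots,w_r$ complex linearly independent. Since $j$ is tame and
$\Omega(\gamma)=e(\beta)$, the norm of $\gamma$ is bounded. Over a compact
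disc in $\Sigma$, only finitely many $\gamma$ can therefore occur.

Fix $\gamma$. It determines $r$ and the real subspace $W$ spanned by the
$w_i$ and $j_bw_i$. The complex structures on $V_b$ for which
\eqref{eq:effective} holds are those which preserve $W$ and are compatible
on $W$ with the symplectic form dual to $\gamma$. They form a closed
submanifold of the space of all complex structures, which has real
dimension $2m^2$. Counting the structures on $W$, those on $V_b/W$, and the
extensions, we find that its codimension is
\[
 2m^2-\big(r(r+1)+2(m-r)^2+2r(m-r)\big)=r(2m-r-1)\ge2m-2 .
\]
There are countably many $\gamma$, so we may choose $j$ transverse to all
these submanifolds in local flat trivializations. If $m\ge3$, no fiber then
contains a curve, and we are done.

Let $m=2$. Then only finitely many fibers contain a stable map of class
$\beta$. Near each such fiber, identify $X$ with
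$\Delta\times V_b/\Lambda_b$, where $\Delta$ is a disc with holomorphic
coordinate $z$ centered at $b$. Choose a $j_b$-linear function
$V_b\to\C$ which is injective on $\Lambda_b$, and let $\lambda$ be the
closed one-form it defines. Every nonconstant stable map $f$ into the
central fiber satisfies
\begin{equation}\label{eq:positive}
 \int f^*(i\lambda\wedge\bar\lambda)>0 .
\end{equation}
Otherwise the holomorphic form $f^*\lambda$ would vanish. Each normalized
component would then lift to $V_b$ and be constant.

Let $\chi(z)$ be a cutoff function equal to $1$ near $z=0$. Define
$J_t$ near each of these fibers by requiring that its $(1,0)$-forms be
spanned by the $j$-linear components of $\vartheta$ and by
\[
 \zeta_t=dz-t\chi(z)\bar\lambda .
\]
Elsewhere set $J_t=J_j$. For small $t>0$, the structure $J_t$ is tame.

Suppose that $J_t$-holomorphic stable maps $f_t$ of genus $g$ and class
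$\beta$ exist for a sequence $t\to0$. By Gromov compactness, a subsequence
converges to a stable map $f$ in one of the special fibers. For small $t$
in this subsequence, $f_t$ lies in the region $\chi=1$ and is homologous to
$f$ in $\Delta\times V_b/\Lambda_b$. Since $f_t^*\zeta_t$ has type $(1,0)$
and $dz$ is exact,
\[
 0\le\int f_t^*(i\zeta_t\wedge\bar\zeta_t)
 =-t^2\int f^*(i\lambda\wedge\bar\lambda).
\]
This contradicts \eqref{eq:positive}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}

For $\beta\ne0$, part~(1) follows from (V1),
Section~\ref{subsec:symplectic} and Proposition~\ref{prop:fiber}. The
complex bundle $TX$ is pulled back from a surface, so it has a trivial
summand of rank $n-1\ge2$. For $\beta=0$ and $g\ge1$, the class in (V4) is
therefore divisible by $c_g(\mathbb E)^2$, which vanishes by Mumford's
relation.

In part~(2), the case $g<g_d$ follows from Lemma~\ref{lem:genus}. If
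$n\ge4$ and $g>g_d$, then $v(g,\beta)<0$ by \eqref{eq:c1}, and (V3)
applies.

By Lemma~\ref{lem:genus} and Proposition~\ref{prop:sections},
\[
 \coprod_{d(\beta)=d}\Mbar_{g_d,0}(X,\beta)
 =\coprod_{\phi\in\operatorname{Cov}_d}\big[H^1(C,\Lambda)/\Aut\phi\big],
\]
and every point is regular of sign $\varepsilon(\phi)$. The fiber of the
pointed moduli space over $f_x$ is $C[k]$. Properties (V2) and (V3) now
give \eqref{eq:formula}. The remaining assertions of part~(3) are in
Lemma~\ref{lem:invertible} and Proposition~\ref{prop:sections}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\Lambda$ be a Fuchsian lattice with $h=2$ and $m=n-1$, as in
Proposition~\ref{prop:existence}, and let $X=X_\Lambda$. Part~(1) was noted
in Section~\ref{subsec:symplectic}.

Let $\beta_0$ be the class of the zero section, and let $t\ge1$ be the
number of holomorphic sections in this class. By \eqref{eq:formula},
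\[
 N_{2,\beta_0}=\varepsilon(\mathrm{id})\,t\ne0 .
\]

In higher degree the signs may vary, so we argue modulo a prime. Let $p>t$
be an odd prime such that $H_2(X,\Z)$ has no $p$-torsion. Consider a stable
map $f$ of genus $g_p=p+1$ and class $p\beta_0$. Its automorphism group
acts freely on the fibers of $\phi=\pi f$, and hence has order $1$ or $p$.
The order is $p$ exactly when $f$ is a cyclic cover of a holomorphic
section, whose class must then be $\beta_0$. The number of such maps is
\[
 t\cdot\frac{p^4-1}{p-1}\equiv t\pmod p .
\]
For a cyclic cover we have $\phi_*\mathcal O_C=\bigoplus_{i\in\Z/p}L^i$
with $L$ of order $p$. For any theta characteristic $\theta$,
Riemann--Roch and Serre duality give
$h^0(\theta\otimes L^i)=h^0(\theta\otimes L^{-i})$. Thus
$h^0(\phi^*\theta)\equiv h^0(\theta)\pmod 2$. Applying this to each
$\rho_a$ shows that $\varepsilon(\phi)=\varepsilon(\mathrm{id})$. It follows
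that $pN_{p+1,\,p\beta_0}$ is an integer congruent to $\pm t$ modulo $p$,
so it is nonzero. The Chern numbers are given by \eqref{eq:c1}.\qed

\section{The cone of curves}\label{sec:cone}

A closed one-form $\eta$ on $\Sigma$ with values in $V$ defines a closed
two-form $\Omega(\pi^*\eta\wedge\vartheta)$ on $X=X_\Lambda$, which is
exact if $\eta$ is. Define $\xi(\beta)\in H^1(\Sigma,V)$ by
\begin{equation}\label{eq:xi}
 \langle\eta,\xi(\beta)\rangle=\int_\beta\Omega(\pi^*\eta\wedge\vartheta).
\end{equation}
Writing $|\xi|^2=\langle\xi,\xi\rangle$, consider the round cone
\[
 \mathcal K=\big\{(d,\xi,e)\in\R\oplus H^1(\Sigma,V)\oplus\R:\
 d\ge0,\ e\ge0,\ |\xi|^2\le2de\big\}.
\]

\begin{prop}\label{prop:cone}
Let $\Lambda$ be even and $n\ge5$. The linear map $(d,\xi,e)$ sends
$\NE(X)$ into $\mathcal K$. Its image contains the extremal ray through
$(1,\eta,\frac12|\eta|^2)$ for every
$\eta\in H^1(\Sigma,\Lambda\otimes\Q)$.
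\end{prop}

\begin{proof}
All signs in \eqref{eq:formula} are positive. By
Theorem~\ref{thm:formula}, the cone $\NE(X)$ is therefore generated by all
the classes $\beta=f_{x*}[C]$. For such a class,
$\langle\eta,\xi(\beta)\rangle=\langle\phi^*\eta,x\rangle$. Taking
$\eta=\xi=\xi(\beta)$, we obtain
\[
 |\xi|^2=\langle\phi^*\xi,x\rangle\le\sqrt d\,|\xi|\,|x|.
\]
Hence $|\xi|^2\le d|x|^2=2de$.

Now let $\eta$ be rational. Choose $N\ge1$ such that $N\eta$ is the image
of a class $\eta'\in H^1(\Sigma,\Lambda)$. The reduction of $\eta'$ modulo
$N$ defines an affine action of $\pi_1\Sigma$ on the finite set
$\Lambda/N\Lambda$. Let $\phi$ be the cover corresponding to the kernel of
this action. Then $\phi^*\eta'$ vanishes in $H^1(C,\Lambda/N\Lambda)$, so
$\phi^*\eta'=Nx$ for some $x\in H^1(C,\Lambda)$. The class of $f_x$ maps to
$\deg\phi\cdot(1,\eta,\frac12|\eta|^2)$.
\end{proof}

\begin{cor}\label{cor:cone}
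Let $\Lambda$ be even, $n\ge5$, and $0<\delta<(n-3)(h-1)$. Then $\NE(X)$ is
not generated by $\NE(X)\cap\{c_1\le\delta\omega\}$ and finitely many rays.
\end{cor}

\begin{proof}
Both $c_1=(n-3)(h-1)d$ and $\omega=d+e$ factor through $(d,\xi,e)$. For
every sufficiently small rational $\eta$, the extremal ray of $\mathcal K$
in Proposition~\ref{prop:cone} lies in the region $c_1>\delta\omega$. If
$\NE(X)$ were generated as stated, extremality would force each of these
infinitely many rays to be the image of one of the finitely many
generating rays.
\end{proof}

Together with Proposition~\ref{prop:existence}, this proves
Corollary~\ref{cor:cone-intro}.

\section{Virasoro constraints for Kuga threefolds}\label{sec:virasoro}

Let $X=X_\Lambda$ and $Y$ be as in Example~\ref{ex:kuga}. They have the same
underlying oriented manifold. Both tangent bundles are topologically pulled
back from $\Sigma$, so $c_2$ and $c_3$ vanish for both. Moreover,
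$c_1(X)=0$ by \eqref{eq:degree}.

Fix a Hodge decomposition of $X$ and a basis $e_a\in H^{p_a,q_a}$ with
$e_0=1$. Let $t_l^a$ be the variable of the insertion $e_a\psi^l$. Let
$F_g$ be the genus $g$ descendant potential, with Novikov variables
$Q^\beta$, and put $Z=\exp\sum_g\hbar^{g-1}F_g$. Set
\[
 b_a=p_a-1,\qquad P_k(x)=x(x+1)\cdots(x+k),\qquad
 \widetilde t_l^a=t_l^a-\delta_{l,1}\delta_{a,0}.
\]
The operator $L_{-1}$ is the string operator. Since the Chern classes of
$X$ vanish, for $k\ge0$ we have
\begin{equation}\label{eq:Lk}
 L_k=\sum_{l,a}P_k(l+b_a)\,\widetilde t_l^a\partial_{l+k,a}
 +\frac\hbar2\sum_{l=0}^{k-1}\sum_{a,a'}(-1)^{l+1}P_k(-l-b_a)\,
  \eta^{aa'}\partial_{l,a}\partial_{k-1-l,a'} .
\end{equation}
Here $\eta^{aa'}$ is the inverse Poincar\'e pairing, and the contraction
follows the Koszul sign rule. Let $\mu$ act on $H^{p,q}$ by $p-\frac32$,
and let $\str$ be the supertrace on $H^*(X,\C)$.

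\begin{prop}\label{prop:low-genus}
For every Hodge decomposition, $\Vir_g$ holds for $2\le g<h$, and $\Vir_1$
is equivalent to $\str\mu^2=0$. For the Hodge decomposition of $Y$, both
$\Vir_0$ and $\Vir_1$ hold.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:formula}, we have $F_g=0$ for $1\le g<h$, and $F_0$
contains only the class $\beta=0$. For $2\le g<h$, every term of the genus
$g$ constraint contains one of these vanishing potentials.

In genus one, the constraints for $k=-1,0$ are trivial. For $k\ge1$, only
the second derivatives of $F_0$ contribute. By (V4), the potential $F_0$ is
obtained from the genus-zero potential of a point by substituting
$t_l=\sum_at_l^ae_a$ and integrating over $X$. Let $w$ be the solution of
$w=\sum_lt_lw^l/l!$. The two-point function of a point \cite{Wit} shows
that the derivative of $F_0$ in the directions $\gamma\psi^l$ and
$\gamma'\psi^{l'}$ is
\[
 \int_X\gamma\,\gamma'\,\frac{w^{l+l'+1}}{l!\,l'!\,(l+l'+1)} .
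\]
Contracting with $\eta^{aa'}$ gives a supertrace, to which only the
component $w_0$ of $w$ in $H^0(X)$ contributes. The genus-one part of
$Z^{-1}L_kZ$ is thus
\[
 -\frac{w_0^k}{2\,k!}\,
 \str\sum_{l=0}^{k-1}(-1)^l\binom{k-1}{l}P_k\big(-l-\mu-\tfrac12\big).
\]
Since $P_k(x)-P_k(x-1)=(k+1)P_{k-1}(x)$, the sum equals
$\frac12(k+1)!\,(\mu^2-\frac14)$. As $\chi(X)=0$, the whole expression is
\[
 -\tfrac14(k+1)\,w_0^k\,\str\mu^2 .
\]
This proves the equivalence. For $Y$, the Libgober--Wood identity
\cite{LWo} gives
\[
 \str\mu^2=\int_Y\Big(\frac14c_3(Y)+\frac16c_1(Y)c_2(Y)\Big)=0 .
\]

It remains to prove $\Vir_0$. The genus-zero constraints hold for the
projective variety $Y$ by \cite{LT} and \cite[Section~4]{Get}. Their
$\beta=0$ part involves only our series $F_0$. Give $t_l^a$ the weight
$p_a+q_a$. Then $F_0$ has weight $6$, and the terms of the constraint
containing $c_1(Y)^i$ have weight $6-2i$. The terms with $i=0$ therefore
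sum to zero by themselves. They form the genus-zero constraint for $X$.
\end{proof}

\begin{lem}\label{lem:span}
The Betti numbers of $X$ are
\[
 b_1(X)=2h,\qquad b_2(X)=8h-4,\qquad b_3(X)=12h-6 .
\]
The classes of holomorphic sections span $H_2(X,\R)$.
\end{lem}

\begin{proof}
We have $V=V_1^{\oplus2}$ and
$\bigwedge^2V=\R^3\oplus\operatorname{Sym}^2V_1$. The local systems $V_1$
and $\operatorname{Sym}^2V_1$ are self-dual and have no invariants. Their
cohomology is thus concentrated in degree one, with dimensions $4h-4$ and
$6h-6$. The differentials
\[
 H^0\big(\Sigma,\textstyle\bigwedge^iV^\vee\big)\longrightarrow
 H^2\big(\Sigma,\bigwedge^{i-1}V^\vee\big)
\]
of the Leray spectral sequence vanish, since the source or the target is
zero. Hence $b_1(X)=2h$, $b_2(X)=1+(8h-8)+3$ and $b_3(X)=6h+(6h-6)$.

Write $\vartheta=(\vartheta_1,\vartheta_2)$, and let $\Omega_1$ be the area
form of $V_1$. Integrate the closed forms
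\[
 \pi^*\sigma,\qquad \Omega(\pi^*\eta\wedge\vartheta),\qquad
 \Omega_1(\vartheta_i\wedge\vartheta_{i'})\quad(1\le i\le i'\le2)
\]
over the section $f_x$, where $\eta$ runs through a basis of
$H^1(\Sigma,V)$. If $x$ has real components $(x_1,x_2)$, the results are
\[
 1,\qquad\langle\eta,x\rangle,\qquad\langle x_i,x_{i'}\rangle .
\]
These are $8h-4$ linearly independent polynomial functions on
$H^1(\Sigma,V)$. They remain independent on the image of
$H^1(\Sigma,\Lambda)$, which is a lattice and hence Zariski dense. The
section classes therefore span a space of dimension at least $b_2(X)$.
\end{proof}

\begin{thm}\label{thm:virasoro}
For the Hodge decomposition of $Y$, the symplectic manifold $X$ satisfies
$\Vir_g$ for every $g<h$. There is no Hodge decomposition for which $X$
satisfies both $\Vir_1$ and $\Vir_h$.
\end{thm}

\begin{proof}
The first assertion is Proposition~\ref{prop:low-genus}. Suppose that
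$\Vir_h$ holds for some Hodge decomposition. Let $\beta$ be the class of a
holomorphic section. Then $N_{h,\beta}>0$ by \eqref{eq:formula}.

The dilaton shift drops out of $L_0$ in \eqref{eq:Lk}, because $1+b_0=0$.
For $e_a\in H^2(X,\C)$, the coefficient of $\hbar^{h-1}Q^\beta t_0^a$ in
$Z^{-1}L_0Z$ is therefore
\[
 (p_a-1)\langle e_a\rangle_{h,\beta}=(p_a-1)\,N_{h,\beta}\int_\beta e_a .
\]
It vanishes for all these $\beta$, so $p_a=1$ by Lemma~\ref{lem:span}. Thus
$H^2=H^{1,1}$, and $H^4=H^{2,2}$ by Poincar\'e duality.

We now estimate $\str\mu^2$. The operator $\mu^2$ equals $\frac94$ on $H^0$
and $H^6$, and $\frac14$ on $H^2$ and $H^4$. On $H^3$ its eigenvalues are
at least $\frac14$. If $p+q$ is $1$ or $5$, the mean of its eigenvalues on
$H^{p,q}$ and $H^{q,p}$ is $1+\frac14(p-q)^2\ge\frac54$. Consequently,
\[
 \str\mu^2\le\frac92+\frac{b_2(X)}2-\frac{5\,b_1(X)}2-\frac{b_3(X)}4
 =4-4h<0 .
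\]
By Proposition~\ref{prop:low-genus}, $\Vir_1$ fails.
\end{proof}

Since $h$ can be arbitrarily large in Example~\ref{ex:kuga},
Theorem~\ref{thm:virasoro-intro} follows.

\appendix
\section{Index of notation}\label{app:notation}

\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Meaning & Reference\\
\midrule
$v(g,\beta)$, $N_{g,\beta}$ & Unpointed virtual dimension and invariant
 & \eqref{eq:vdim}\\
$\Lambda$, $V$, $\rho_a$ & Fuchsian lattice, its real form, its monodromies
 & Def.~\ref{def:lattice}\\
$d(\beta)$, $e(\beta)$, $g_d$ & Base degree, vertical area, and $d(h-1)+1$
 & Thm.~\ref{thm:formula}\\
$\varepsilon(\phi)$ & Sign of an unramified cover & \eqref{eq:sign}\\
$\vartheta$, $J_j$ & Vertical projection, fibered almost complex structure
 & Sec.~\ref{subsec:symplectic}\\
$D_\phi$ & Vertical Cauchy--Riemann operator
 & Sec.~\ref{subsec:operator}\\
$f_x$ & Holomorphic lift in the class $x\in H^1(C,\Lambda)$
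 & Prop.~\ref{prop:sections}\\
$\xi(\beta)$ & Component of a curve class in $H^1(\Sigma,V)$
 & \eqref{eq:xi}\\
$Y$ & Projective Kuga threefold & Ex.~\ref{ex:kuga}\\
$L_k$, $\mu$ & Virasoro operators and Hodge grading operator
 & Sec.~\ref{sec:virasoro}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
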